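\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\tsp}{\mathsf{tsp}}
\newcommand{\yes}{\textup{\textsc{yes}}}
\newcommand{\no}{\textup{\textsc{no}}}
\newcommand{\Yg}{\mathsf Y}
\newcommand{\Ng}{\mathsf N}
\newcommand{\fy}{f_{\mathsf y}}
\newcommand{\fn}{f_{\mathsf n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbb E}
\newcommand{\col}{\mathrm{col}}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\pll}{\mathrm{par}}

\title{A Near-Quadratic Lower Bound for One-Pass Metric TSP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

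\begin{abstract}
In a metric stream, the $\binom n2$ distances of an $n$-point metric arrive one by one in adversarial order. We study how much memory is needed to estimate the length of a shortest traveling salesman tour in this model.

With $\widetilde O(n)$ bits, one pass gives a factor of $2$ and two passes give $1.96$. Chen, Khanna and Tan asked whether a single pass can also beat $2$. We show that this takes almost quadratic space: for all fixed $\eta,\gamma\in(0,1)$, every randomized one-pass $(2-\eta)$-estimator uses more than $n^{2-\gamma}$ bits. The previous lower bound was $\Omega(n)$. The same construction shows that a linear sketch needs $n^{2-o(1)}$ bits to estimate the size of a maximum matching within any constant factor.
\end{abstract}

\section{Introduction}

The \emph{metric traveling salesman problem} (TSP) asks for a shortest cycle through all points of a finite metric space. Doubling a minimum spanning tree gives a $2$-approximation, and with the whole input at hand one can reach $3/2$~\cite{Chr76} and slightly less~\cite{KKO21}. Much recent work asks whether the factor $2$ can still be beaten with sublinear time or space, when only the \emph{length} of the tour is wanted~\cite{CKK20,CKT23a,BRRS24,Ali26,AN26,AB26}.

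\smallskip
We work with \emph{metric streams}. The input is a metric $w$ on $n$ points, and every entry $w(u,v)$ appears in the stream exactly once. We write $\tsp(w)$ for the length of a shortest tour. A minimum spanning tree can be maintained in one pass with $\widetilde O(n)$ bits, so a factor of $2$ comes cheaply.

\smallskip
Chen, Khanna and Tan~\cite{CKT23a} studied what lies below $2$. They gave a two-pass $1.96$-estimator that uses $\widetilde O(n)$ bits. They also showed that a one-pass $(2-\eta)$-estimator needs $\Omega(\eta^2n^2)$ bits in \emph{graph streams}, where the stream lists the edges of a weighted graph and $w$ is its shortest-path metric. That bound does not carry over to metric streams. In a graph stream a late edge can change many distances at once. In a metric stream every entry is final, and the triangle inequality ties late entries to early ones. For one pass over a metric stream they proved $\Omega(n^2)$ bits for the exact value and $\Omega(n)$ bits for a constant factor, and they left the factor $2-\eta$ as an open problem.

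The available evidence pointed toward an algorithm. One pass and $\widetilde O(n)$ bits do beat $2$ on shortest-path metrics of unweighted graphs~\cite{CKK20,BRRS24}. Moreover, Azarmehr and Behnezhad~\cite{AB26} recently beat $2$ on all metrics with $n^{2-\Omega(1)}$ distance queries.

\subsection{Our results}

We answer the question in the negative, with the optimal exponent.

\begin{theorem}\label{thm:main}
Let $\eta,\gamma\in(0,1)$ be constants and let $n$ be sufficiently large. There are an integer $g\le n^\gamma$, a fixed order of the pairs, and a distribution over $n$-point metrics with all nonzero distances in $\{1,g,2g\}$, such that the following holds. Every randomized one-pass algorithm with at most $n^{2-\gamma}$ bits of memory outputs a number $\widehat C$ with
\[
  \tsp(w)\ \le\ \widehat C\ \le\ (2-\eta)\,\tsp(w)
\]
with probability less than $2/3$.
\end{theorem}

Thus the one-pass space complexity jumps from $\widetilde O(n)$ at factor $2$ to $n^{2-o(1)}$ at every smaller constant factor. A non-adaptive query algorithm can be run on the stream by storing its answers, at two bits each. Hence beating $2$ also requires $n^{2-o(1)}$ non-adaptive queries, and adaptivity is essential to the result of~\cite{AB26}.

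The construction has a second consequence. In a \emph{simultaneous protocol}, the edges of a simple graph are partitioned among players who share a random string, and each player sends one message to a referee. A linear sketch of $S$ bits gives such a protocol with $S$-bit messages, because the referee can add the sketches.

\begin{theorem}\label{thm:matching}
Let $\alpha>1$ and $\gamma\in(0,1)$ be constants and let $n$ be sufficiently large. Suppose a simultaneous protocol for $n^\gamma$ players estimates the maximum matching size of $n$-vertex graphs within a factor $\alpha$, with probability at least $2/3$. Then some message has more than $n^{2-\gamma}$ bits. In particular, every linear sketch for this task has more than $n^{2-\gamma}$ bits.
\end{theorem}

Assadi, Khanna and Li~\cite{AKL17} used simultaneous protocols to study this task in dynamic graph streams. They proved a lower bound of $n^{2-O(\eps)}$ for the factor $1+\eps$. For a general factor $\alpha$ they left a gap between $\Omega(n/\alpha^2)$ and $\widetilde O(n^2/\alpha^4)$. For sketches and constant $\alpha$, Theorem~\ref{thm:matching} closes this gap up to a factor $n^{o(1)}$.

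\begin{table}[t]
\centering\small
\begin{tabular}{@{}llll@{}}
\toprule
Task & Lower bound & Upper bound & Reference\\
\midrule
Graph stream, one pass, factor $2-\eta$ & $\Omega(\eta^2n^2)$ & $\widetilde O(n^2)$ & \cite{CKT23a}\\
Metric stream, two passes, factor $1.96$ & & $\widetilde O(n)$ & \cite{CKT23a}\\
Metric stream, one pass, factor $2$ & $\Omega(n)$ & $\widetilde O(n)$ & \cite{CKT23a}\\
Metric stream, one pass, factor $2-\eta$ & $\Omega(n)$ & $\widetilde O(n^2)$ & \cite{CKT23a}\\
\quad\textbf{this paper} & $\boldsymbol{n^{2-o(1)}}$ & & Theorem~\ref{thm:main}\\
\midrule
Sketching matching size, constant factor & $\Omega(n)$ & $\widetilde O(n^2)$ & \cite{AKL17}\\
\quad\textbf{this paper} & $\boldsymbol{n^{2-o(1)}}$ & & Theorem~\ref{thm:matching}\\
\bottomrule
\end{tabular}
\caption{Space in bits for estimating the TSP cost (top) and the maximum matching size (bottom).}
\end{table}

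\subsection{Overview of the proof}

\paragraph{The two distributions.}
The points are divided into $\Theta(N)$ \emph{sites} of $g$ points each, where $g$ is a small power of $N$. The first part of the stream describes a random graph on the sites. Points of adjacent sites are at distance $g$, and points of non-adjacent sites are at distance $2g$. The last part gives the distances inside the sites. These are $1$ in an \emph{ordinary} site and $2g$ in a \emph{special} site. All points of a site look the same from outside, so either choice is consistent with the earlier entries.

The special sites form \emph{groups} of constant size $d$, with no edges between different groups. In the \yes{} distribution every group induces a fixed graph $\Yg$ with an almost perfect matching. In the \no{} distribution it induces a fixed graph $\Ng$ with a tiny vertex cover.

\paragraph{The gap in cost.}
An ordinary site is a tight cluster, so its cost is negligible. In a \yes{} instance the tour zigzags between matched special sites and pays about $g$ per special point. In a \no{} instance almost all special points are at pairwise distance $2g$, and the tour pays about $2g$ for each.

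\paragraph{Why the difference is hard to see.}
The algorithm has to summarize the graph before it learns which sites are special. With $N^{2-\delta}$ bits it can afford all edges at an $N^{-\delta}$ fraction of the sites, so it may see some members of a group completely. We therefore choose $\Yg$ and $\Ng$ so that, after a random relabeling, they agree in distribution on every set of pairs that does not contain $k$ disjoint pairs (Lemma~\ref{lem:trade}). The constant $k$ can be made as large as we like at no loss in the gap.

\paragraph{Counting revealed pairs.}
A geometric host graph offers about $N^d$ \emph{blocks}, each of which arranges the vertices into groups in a different way. The special groups come from one hidden block. Disjoint pairs of a group lie at nearly independent positions, so a memory that knows an $N^{-\delta}$ fraction of the pairs should know $k$ disjoint pairs of a given group with probability about $N^{-\delta k}$. For large $k$ this survives a union bound over all groups of the block.

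The memory may hold arbitrary functions of the input, and the choice of the other special groups leaks further information. To handle both, we give each host vertex two sites and let a hidden pointer select one. An entropy argument then shows that a typical selected pair is almost unbiased, even given the memory and all parallel selected pairs (Lemma~\ref{lem:bias}). These biases multiply over disjoint pairs (Lemma~\ref{lem:sparsity}).

\paragraph{Comparison with earlier constructions.}
The plan comes from the query lower bound for metric Steiner tree of Mahabadi, Tarnawski and Vakilian~\cite{MTV26}, which builds on~\cite{CKT23b}. They hide special terminals among tight clusters. They use two gadgets with equal containment counts, and hence equal views, on small sets. They regroup the terminals in many blocks, hide the decisive block, and show that few groups are touched in enough places. We follow each of these steps. Their gadgets lose approximation factor as the order of indistinguishability grows, a loss that~\cite{MRTV26} removes for Steiner tree by moment matching. Both papers bound what individual queries reveal, and neither applies to a bounded memory that reads the whole input.

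Several other ingredients are also known. The graphs $\Yg$ and $\Ng$ come from the degree-padding and lifting construction of Kapralov, Mitrovi\'c, Norouzi-Fard and Tardos~\cite{KMNT20}, which is related to~\cite{KMW16}. We include a proof because we need the construction in a slightly different form. The host is a Ruzsa--Szemer\'edi graph of Euclidean type~\cite{RS78,AMS12}. Such graphs entered streaming lower bounds in~\cite{GKK12}, and~\cite{AKL17} combined them with hidden parities~\cite{VY11} to get factors close to $1$. Multiplying biases across players is the idea behind streaming XOR lemmas~\cite{AN21}. What is new here is the reduction to metric streams, and the argument that hides gadgets with an arbitrarily large gap in a dense host.

\subsection{Organization}
Section~\ref{sec:prelim} describes the models. Section~\ref{sec:constr} builds the two distributions, compares their costs and proves the local indistinguishability. Section~\ref{sec:hybrid} reduces the problem to products of biases, which Sections~\ref{sec:bias} and~\ref{sec:sparsity} bound. Section~\ref{sec:proof} proves Theorem~\ref{thm:main}, and Appendix~\ref{sec:matching} proves Theorem~\ref{thm:matching}.

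\section{Preliminaries}\label{sec:prelim}

\begin{definition}[One-pass algorithm]
A one-pass algorithm with $S$ bits of memory reads the triples $(u,v,w(u,v))$ in the given order and keeps at most $S$ bits between consecutive triples. Its computation is unrestricted, and it has free access to a read-only random string.
\end{definition}

\paragraph{Transcripts.}
In a \emph{protocol}, several players with private inputs take turns writing on a blackboard. The final content $\Pi$ is the \emph{transcript}. A \emph{referee}, who has an input of his own and never writes, then outputs a bit. For a deterministic protocol we use two standard facts.
\begin{enumerate}[label=\textup{(R\arabic*)},leftmargin=2.8em,itemsep=1pt]
\item\label{R1} The players' inputs that produce a given transcript form a product set.
\item\label{R2} The output is a function of the transcript and the referee's input.
\end{enumerate}

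Entropy $H$ is measured in bits. We write $\hom(F,G)$ and $\inj(F,G)$ for the numbers of homomorphisms and of injective homomorphisms from $F$ to $G$. We need three textbook results.

\begin{proposition}[Pinsker's inequality, see~\cite{CT06}]\label{prop:pinsker}
A random variable $Z\in\{\pm1\}$ with mean $\beta$ satisfies $\beta^2\le2(1-H(Z))$.
\end{proposition}

\begin{proposition}[see {\cite[Chapter 5]{Lov12}}]\label{prop:inj}
For simple graphs $F$ and $G$, the number $\inj(F,G)$ is a linear combination, with coefficients independent of $G$, of the numbers $\hom(F',G)$, where $F'$ ranges over the loopless graphs obtained from $F$ by identifying vertices.
\end{proposition}

\begin{proposition}[residual finiteness of free groups, see~\cite{LS77}]\label{prop:group}
For every finite set $I$ and every $L$, there is a finite group with elements $(\sigma_i)_{i\in I}$ such that no nonempty reduced word of length at most $L$ in the $\sigma_i^{\pm1}$ equals the identity.
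\end{proposition}

\section{The two distributions}\label{sec:constr}

Fix constants $\eps\in(0,\frac12)$ and $\delta\in(0,\frac1{10}]$, and put $k:=\lceil6/\delta\rceil$. Call a set of pairs \emph{narrow} if it does not contain $k$ pairwise disjoint pairs.

\paragraph{The two gadgets.}
The following lemma is proved in Section~\ref{sec:trade}.

\begin{lemma}\label{lem:trade}
There are an integer $d$ and graphs $\Yg,\Ng$ on $[d]$ with these properties.
\begin{enumerate}[label=\textup{(\alph*)},itemsep=1pt]
\item $\Yg$ has a matching that covers at least $(1-\eps)d$ vertices.
\item $\Ng$ has a vertex cover of size at most $\eps d$.
\item For every narrow $T\subseteq\binom{[d]}2$, uniformly random relabelings of $\Yg$ and of $\Ng$ have identically distributed intersections with $T$.
\end{enumerate}
\end{lemma}

Encode a graph on $[d]$ by a vector $z\in\{\pm1\}^{\binom{[d]}2}$, with $+1$ for an edge, and put $\theta:=2^{-\binom d2}$. Let $\fy(z)$ and $\fn(z)$ be the probabilities that a random relabeling of $\Yg$, respectively $\Ng$, equals $z$. Expand their difference as
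\[
  \fy(z)-\fn(z)=\sum_{T\subseteq\binom{[d]}2}c_T\prod_{ab\in T}z_{ab}.
\]
The coefficient $c_T$ is $\theta$ times the difference between the two expectations of $\prod_{ab\in T}z_{ab}$. Hence
\begin{equation}\label{eq:coeff}
  c_T=0\ \text{ for narrow }T,\qquad\text{and}\qquad\sum_T|c_T|\le2 .
\end{equation}

\paragraph{The host graph.}
Let $q$ be a growing integer, and set
\[
  \ell:=\lceil4d^2/\delta\rceil,\qquad N:=q^\ell,\qquad m:=\lceil N^{1-\delta}\rceil .
\]
Asymptotic notation treats $\eps,\delta,k,d,\ell$ as constants. Since $q^{2d^2}\le N^{\delta/2}$, for large $q$ we have
\begin{equation}\label{eq:loss}
  (3\ell q^2)^{d^2}\le N^\delta .
\end{equation}
Classify the $N^d$ tuples $y=(y_1,\dots,y_d)$ of vectors in $[q]^\ell$ by their squared distances $\|y_a-y_b\|^2$. Each squared distance takes at most $\ell q^2$ values. Let $\mathcal Y$ be a largest class, and let $\mu_{ab}$ be its squared distances. By \eqref{eq:loss},
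\begin{equation}\label{eq:frames}
  |\mathcal Y|\ge N^{d-\delta}.
\end{equation}
The \emph{host} has $d$ parts $V_1,\dots,V_d$, which are disjoint copies of $[2q]^\ell$. For $a<b$ its edges between $V_a$ and $V_b$ are
\[
  E_{ab}:=\{(u,v)\in V_a\times V_b:\ \|u-v\|^2=\mu_{ab}\}.
\]
There are no edges inside a part.

\paragraph{Blocks and groups.}
For $y\in\mathcal Y$ and $t\in[q]^\ell$, the \emph{group} $(y,t)$ consists of the $d$ vertices $t+y_a\in V_a$. It is a clique of the host, with edges $e_{ab}(y,t):=(t+y_a,\,t+y_b)$.

\begin{lemma}\label{lem:block}
For every $y\in\mathcal Y$ there is a set $B_y\subseteq[q]^\ell$ of size $m$ such that the groups $(y,t)$ with $t\in B_y$ are vertex-disjoint, and no host edge joins two of them.
\end{lemma}

\begin{proof}
The map $t\mapsto(\langle t,y_a-y_1\rangle)_{a\in[d]}$ takes at most $(3\ell q^2)^d\le N^\delta$ values, so it is constant on some set $B_y$ of size $m$. For distinct $t,t'\in B_y$, the vector $t-t'$ is nonzero and orthogonal to every $y_a-y_b$. So $t+y_a\ne t'+y_a$, and for $a\ne b$,
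\[
  \|(t+y_a)-(t'+y_b)\|^2=\|t-t'\|^2+\|y_a-y_b\|^2>\|y_a-y_b\|^2 .
\]
The two vertices are therefore not adjacent.
\end{proof}

We fix these sets once and for all, and call the $m$ groups indexed by $B_y$ the \emph{block} $y$.

\paragraph{The hidden data.}
Every host vertex $u$ has two \emph{sites} $(u,0)$ and $(u,1)$, which belong to the same part as $u$. The number of sites is $s:=2d(2q)^\ell=\Theta(N)$. We draw the following, the first three independently.
\begin{enumerate}[label=\textup{(C\arabic*)},leftmargin=2.8em,itemsep=2pt]
\item For each host edge $e=(u,v)$ and all $i,j\in\{0,1\}$, an independent uniform sign $x_e(i,j)$. The sites $(u,i)$ and $(v,j)$ are \emph{adjacent} if this sign is $+1$. No other sites are adjacent. We write $x^{ab}$ for the signs of $E_{ab}$.
\item A uniformly random \emph{hidden block} $y\in\mathcal Y$.
\item An independent uniform \emph{pointer} $\pi(u)\in\{0,1\}$ for each host vertex $u$. The \emph{selected sign} of $e=(u,v)$ is $z_e:=x_e(\pi(u),\pi(v))$. For $t\in B_y$, let $z^t:=(z_{e_{ab}(y,t)})_{a<b}$.
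\item For each $t\in B_y$, a \emph{flag} $\omega_t\in\{0,1\}$. Given (C1)--(C3), the flags are independent, and $\omega_t=1$ with probability $\fy(z^t)$ in the \yes{} distribution and $\fn(z^t)$ in the \no{} distribution.
\end{enumerate}
A site $(u,\pi(u))$ is \emph{special} if $u$ lies in a group $(y,t)$ with $\omega_t=1$. All other sites are \emph{ordinary}. The two distributions differ only in (C4).

\begin{lemma}\label{lem:special}
In both distributions the number of flagged groups is binomial with parameters $m$ and $\theta$. The special sites induce a disjoint union of copies of $\Yg$ in the \yes{} distribution, and of $\Ng$ in the \no{} distribution.
\end{lemma}

\begin{proof}
The vectors $z^t$ are independent and uniform, and both $\fy$ and $\fn$ have average $\theta$. A group can be flagged only if $z^t$ is isomorphic to the corresponding gadget. By Lemma~\ref{lem:block}, no edge joins two groups.
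\end{proof}

\paragraph{The metric.}
Let $n$ satisfy $g:=\lfloor n/s\rfloor\ge N^{2\delta}$. Give each site $g$ points. The remaining $n-sg<s$ points form one extra ordinary site, adjacent to nothing. For distinct points $u,v$ set
\[
  w(u,v):=\begin{cases}
  1,& u,v\text{ lie in the same ordinary site},\\
  g,& u,v\text{ lie in adjacent sites},\\
  2g,&\text{otherwise.}
  \end{cases}
\]

\begin{lemma}
The function $w$ is a metric.
\end{lemma}

\begin{proof}
Take distinct points $u,v,v'$. If $w(u,v)$ and $w(v,v')$ are both at least $g$, their sum is at least $2g\ge w(u,v')$. Otherwise, by symmetry, $u$ and $v$ lie in the same ordinary site. Then $w(u,v')=w(v,v')$.
\end{proof}

\subsection{Comparison of the optimal costs}

Let $P$ be the number of points in special sites.

\begin{lemma}\label{lem:gap}
Let $q$ be large, and suppose that at least $\theta m/2$ groups are flagged. Then $\tsp(w)\le(1+3\eps)gP$ in a \yes{} instance, and $\tsp(w)\ge2(1-\eps)gP$ in a \no{} instance.
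\end{lemma}

\begin{proof}
We have $P\ge gd\theta m/2=\Omega(N^{1+\delta})$ and $s=O(N)$, so $s\le\eps P/6$.

\emph{The \yes{} instance.} By Lemmas~\ref{lem:trade}(a) and~\ref{lem:special}, some matching covers all but an $\eps$ fraction of the special sites. Cover each matched pair of sites by one path that alternates between them. These paths have total length at most $gP$. Cover each ordinary site by one path of unit edges, for a total length of at most $n\le2gs$. Each of the remaining points, of which there are at most $\eps P$, is a path by itself. There are at most $2s+\eps P$ paths, and joining them into a tour costs at most $2g$ per path. The total is at most $gP+6gs+2\eps gP\le(1+3\eps)gP$.

\emph{The \no{} instance.} By Lemmas~\ref{lem:trade}(b) and~\ref{lem:special}, a $1-\eps$ fraction of the special sites are pairwise non-adjacent. They contain at least $(1-\eps)P$ points at pairwise distance $2g$. Shortcutting a tour to these points does not lengthen it.
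\end{proof}

\subsection{Narrow sets see nothing}\label{sec:trade}

For a vertex $v$ of a graph, let $\col_0(v)$ be a fixed symbol, and let $\col_{j+1}(v)$ be the multiset of the values $\col_j(u)$ over the neighbors $u$ of $v$. Thus $\col_1(v)$ records the degree, and by induction $\col_{j+1}(v)$ determines $\col_j(v)$. Two graphs are \emph{$j$-equivalent} if they have the same multiset of values $\col_j$.

\begin{proof}[Proof of Lemma~\ref{lem:trade}]
Put $r:=4k$.

\emph{Padding the degrees.} For $j=1,\dots,r$ we build $j$-equivalent graphs $\Yg_j$ and $\Ng_j$. Each has a set of \emph{spare} vertices, of the same size in both. The non-spare vertices of $\Yg_j$ have a perfect matching, and the spare vertices of $\Ng_j$ form a vertex cover.

Let $h:=\lceil2/\eps\rceil$. The graph $\Yg_1$ is a clique on $h+1$ spare vertices together with $h(h+1)/2$ disjoint edges. The graph $\Ng_1$ consists of $h+1$ disjoint stars with $h$ leaves each, whose centers are spare. The degree sequences agree, and the fraction of spare vertices is at most $\eps/2$.

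Given $\Yg_j$ and $\Ng_j$, let $D$ be their common maximum degree and let $M:=\lceil2r/\eps\rceil$. Apply the following to each graph. Take $M$ disjoint copies, add new spare vertices $o_1,\dots,o_D$, and join every old vertex $v$ to all $o_a$ with $a>\deg(v)$. Here $\deg$ is the old degree. The matching and the cover persist, and the fraction of spare vertices grows by at most $1/M$. It therefore stays at most $\eps$ throughout.

Write $\col'$ for the colors in the new graphs. We claim that for $1\le i\le j+1$,
\begin{enumerate}[label=\textup{(\roman*)},itemsep=1pt]
\item $\col'_i(o_a)$ is the same in both graphs, for every $a$; and
\item there is one map $\psi_i$ such that $\col'_i(v)=\psi_i(\col_{i-1}(v))$ for all old vertices $v$ of both graphs.
\end{enumerate}
For $i=1$ this holds because the old degree sequences agree and every old vertex now has degree $D$. Suppose it holds for some $i\le j$. Then $\col'_{i+1}(o_a)$ is the multiset of the values $\psi_i(\col_{i-1}(v))$ over the old $v$ with $\deg(v)<a$. Both $\col_{i-1}(v)$ and $\deg(v)$ are functions of $\col_j(v)$, so (i) follows from $j$-equivalence. For an old vertex $v$, the multiset $\col'_{i+1}(v)$ consists of $\psi_i(\col_{i-1}(u))$ for the old neighbors $u$, and $\col'_i(o_a)$ for $a>\deg(v)$. This is a function of $\col_i(v)$, which gives (ii). The case $i=j+1$ shows that the new graphs are $(j+1)$-equivalent.

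\emph{Removing short cycles.} Orient the edges of $\Yg_r$ and $\Ng_r$. Take a finite group $\mathcal G$ from Proposition~\ref{prop:group}, with one element $\sigma_e$ per edge and $L=2r+1$. Replace each vertex $v$ by $\{v\}\times\mathcal G$, and each edge $e=(u,v)$ by the edges joining $(u,\xi)$ to $(v,\xi\sigma_e)$ for $\xi\in\mathcal G$. Call the results $\Yg$ and $\Ng$, and let $d$ be their common number of vertices.

Matchings and vertex covers lift, which gives (a) and (b). The vertex $(v,\xi)$ has the same colors as $v$, so $\Yg$ and $\Ng$ are $r$-equivalent. A cycle projects to a closed walk that never backtracks, and so yields a reduced word equal to the identity. Hence there is no cycle of length at most $2r+1$, and every ball of radius $r$ induces a tree.

This rooted tree is determined by $\col_r$ of its root. To see it, let $u$ be a child of $v$. For $i\ge1$, the subtree of depth $i$ below $u$ is determined by $\col_i(u)$ and $\col_{i-1}(v)$. This follows by induction on $i$, because removing one copy of $\col_{i-1}(v)$ from $\col_i(u)$ leaves the colors of the children of $u$. So $\Yg$ and $\Ng$ have the same multiset of rooted balls of radius $r$.

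\emph{Comparing containment counts.} Let $F$ be a graph with a vertex cover of size at most $2k$. Each component of $F$ has diameter at most $4k=r$. The number of homomorphisms of a component that send a chosen vertex to $v$ thus depends only on the ball of radius $r$ around $v$. Summing over $v$ and multiplying over components gives $\hom(F,\Yg)=\hom(F,\Ng)$. Identifying vertices does not increase the vertex cover number, so $\inj(F,\Yg)=\inj(F,\Ng)$ by Proposition~\ref{prop:inj}.

Now let $T$ be narrow and $T'\subseteq T$. The endpoints of a maximal matching of $T'$ form a vertex cover of size less than $2k$. If $T'$ spans $j$ vertices, a random relabeling of a graph $G$ on $[d]$ contains $T'$ with probability $\inj(T',G)\,(d-j)!/d!$. This is the same for $\Yg$ and $\Ng$. By inclusion--exclusion, these probabilities determine the distribution of the intersection with $T$, which proves (c).
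\end{proof}

\section{The hybrid argument}\label{sec:hybrid}

Consider the following game. There is one player for each pair $a<b$, who holds $x^{ab}$. The referee holds $(y,\pi,\omega)$ and must tell \yes{} from \no{}.

In Sections~\ref{sec:hybrid}--\ref{sec:sparsity} we fix a deterministic protocol and a transcript $\tau$ of positive probability. \emph{All probabilities, expectations and entropies in these sections are conditioned on $\Pi=\tau$.} By~\ref{R1}, the variables $x^{ab}$ are then independent, and each is uniform on some set $X_{ab}$. The block $y$ and the pointers $\pi$ remain uniform and independent of the signs. The \emph{deficiency} of player $ab$ is
\[
  \Delta_{ab}:=4|E_{ab}|-\log_2|X_{ab}| .
\]

\begin{definition}
Two edges $(u,v)$ and $(u',v')$ of $E_{ab}$ are \emph{parallel} if $v-u=v'-u'$. Let $\pll(e)$ be the set of edges other than $e$ that are parallel to $e$. The \emph{bias} of $e$ is
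\[
  \beta_e:=\Ex\bigl[z_e\bigm|\pi,\ (z_{e'})_{e'\in\pll(e)}\bigr].
\]
\end{definition}

Parallel edges are vertex-disjoint. For $e\in E_{ab}$, the bias $\beta_e$ is a function of $x^{ab}$ and of the pointers on $V_a\cup V_b$.

\begin{lemma}\label{lem:hybrid}
The total variation distance between the \yes{} and \no{} distributions of $(y,\pi,\omega)$ is at most
\[
  \sum_T|c_T|\cdot\Ex\Bigl[\ \sum_{t\in B_y}\ \prod_{ab\in T}|\beta_{e_{ab}(y,t)}|\Bigr].
\]
\end{lemma}

\begin{proof}
The block $y$ has the same distribution in both cases, so we may fix it and average at the end. Switch the rule for the flags from $\fn$ to $\fy$, one group at a time, and consider the step that switches group $t$.

Let $\mathcal F$ consist of $\pi$ and, for every $a<b$, the selected signs of all edges in $\pll(e_{ab}(y,t))$. For $t'\ne t$, the edge $e_{ab}(y,t')$ lies in $\pll(e_{ab}(y,t))$. So $\mathcal F$ determines every $z^{t'}$ with $t'\ne t$. Given $\mathcal F$, the other flags are therefore independent of $\omega_t$, and their distribution is the same before and after the step. The distance caused by the step is thus at most
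\[
  \Ex\Bigl|\Ex\bigl[\fy(z^t)-\fn(z^t)\bigm|\mathcal F\bigr]\Bigr| .
\]
Given $\pi$, the rest of $\mathcal F$ imposes a separate condition on each of the independent variables $x^{ab}$. Hence the coordinates of $z^t$ are independent given $\mathcal F$, with means $\beta_{e_{ab}(y,t)}$. The inner expectation equals $\sum_Tc_T\prod_{ab\in T}\beta_{e_{ab}(y,t)}$. Apply the triangle inequality and sum over $t$.
\end{proof}

\section{What a short transcript can reveal}\label{sec:bias}

Without the pointers, the parity of a parallel class would determine each of its signs from the others. The next lemma shows that the pointers remove this effect.

\begin{lemma}\label{lem:bias}
For all $a<b$ we have $\sum_{e\in E_{ab}}\Ex[\beta_e^2]\le2\Delta_{ab}$.
\end{lemma}

\begin{proof}
For a fixed assignment $p$ of pointers, let $z^p_e$ be the sign of $e$ that $p$ selects. Write $z^p$ and $z^p_{\pll(e)}$ for the vectors of these signs over $E_{ab}$ and over $\pll(e)$. Let $\bar p$ be $p$ with every pointer flipped. Proposition~\ref{prop:pinsker} gives
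\begin{equation}\label{eq:pins}
  \Ex[\beta_e^2]\le2\Bigl(1-\Ex_p\,H\bigl(z^p_e\bigm|z^p_{\pll(e)}\bigr)\Bigr),
\end{equation}
where $p$ is uniform. The edges of $\pll(e)$ avoid both endpoints of $e$. Flipping the pointers at their endpoints therefore preserves $z^p_e$, and it also preserves the distribution of $p$. Since further conditioning cannot increase entropy,
\[
  \Ex_p\,H\bigl(z^p_e\bigm|z^p_{\pll(e)}\bigr)
  =\Ex_p\,H\bigl(z^p_e\bigm|z^{\bar p}_{\pll(e)}\bigr)
  \ge\Ex_p\,H\bigl(z^p_e\bigm|z^{\bar p}\bigr).
\]
Now fix $p$. The $3|E_{ab}|$ signs of $x^{ab}$ that $p$ does not select include all of $z^{\bar p}$. By the chain rule and subadditivity,
\[
  4|E_{ab}|-\Delta_{ab}=H(x^{ab})
  \le3|E_{ab}|+H(z^p\mid z^{\bar p})
  \le3|E_{ab}|+\sum_{e\in E_{ab}}H(z^p_e\mid z^{\bar p}).
\]
The last sum is thus at least $|E_{ab}|-\Delta_{ab}$. Summing \eqref{eq:pins} over $e$ finishes the proof.
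\end{proof}

\section{Few groups have $k$ disjoint biased pairs}\label{sec:sparsity}

The protocol decides where the large biases lie, so the next bound must hold however they are placed. It uses only their total size and the randomness of the hidden block.

\begin{lemma}\label{lem:sparsity}
Suppose that $\Delta_{ab}\le2N^{2-\delta}$ for all $a<b$. If $T$ is not narrow, then
\[
  \Ex\Bigl[\ \sum_{t\in B_y}\ \prod_{ab\in T}|\beta_{e_{ab}(y,t)}|\Bigr]\le2^kN^{\delta-2}.
\]
\end{lemma}

\begin{proof}
Choose disjoint pairs $a_1b_1,\dots,a_kb_k$ in $T$, and bound the other factors by $1$. For $(u,v)\in V_{a_i}\times V_{b_i}$, put $\lambda_i(u,v):=\Ex|\beta_{(u,v)}|$ if $(u,v)$ is a host edge, and $\lambda_i(u,v):=0$ otherwise. Lemma~\ref{lem:bias} gives $\sum_{u,v}\lambda_i(u,v)^2\le4N^{2-\delta}$.

Fix $y$ and $t$. The $k$ remaining biases depend on the inputs of different players and on the pointers of disjoint parts, so they are independent. The expectation of the product of their absolute values is $\prod_i\lambda_i(t+y_{a_i},t+y_{b_i})$.

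This quantity is defined and nonnegative for all $t\in[q]^\ell$ and all tuples $y\in([q]^\ell)^d$. Extend the sum from $B_y$ to $[q]^\ell$, and the average from $\mathcal Y$ to all tuples. By \eqref{eq:frames}, the second step costs a factor of at most $N^\delta$. The vectors $y_a$ are now independent and uniform, so the expression in the lemma is at most
\[
  N^\delta\sum_{t\in[q]^\ell}\ \prod_{i=1}^k\Bigl(\frac1{N^2}\sum_{u,v\in[q]^\ell}\lambda_i(t+u,t+v)\Bigr).
\]
By Cauchy--Schwarz, each of the $k$ factors is at most $(4N^{2-\delta}/N^2)^{1/2}=2N^{-\delta/2}$. As $\delta k/2\ge3$, the total is at most $N^\delta\cdot N\cdot2^kN^{-3}$.
\end{proof}

\section{Proof of the theorem}\label{sec:proof}

We first combine the last three sections into a lower bound for the game. A streaming algorithm will then give a protocol that violates it.

\begin{lemma}\label{lem:tv}
Let $q$ be large. For every randomized protocol whose transcript has at most $N^{2-\delta}$ bits, the referee's acceptance probabilities on the \yes{} and \no{} distributions differ by at most $1/N$.
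\end{lemma}

\begin{proof}
By averaging over the random string, we may assume that the protocol is deterministic. Pad its transcript to exactly $c:=\lfloor N^{2-\delta}\rfloor$ bits. The transcript depends only on the signs, so its distribution is the same in both cases.

Transcripts of probability below $2^{-2c}$ have total probability at most $2^{-c}$. Any other transcript $\tau$ has $\sum_{a<b}\Delta_{ab}=-\log_2\Pr[\Pi=\tau]\le2c$, so Lemma~\ref{lem:sparsity} applies to it. By Lemma~\ref{lem:hybrid} and \eqref{eq:coeff}, given $\Pi=\tau$ the two distributions of the referee's input are at distance at most $2^{k+1}N^{\delta-2}$. By~\ref{R2}, the acceptance probabilities differ by at most $2^{-c}+2^{k+1}N^{\delta-2}\le1/N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\eps:=\eta/8$ and $\delta:=\gamma/10$. Given $n$, let $q$ be the largest integer with $s\lceil N^{2\delta}\rceil\le n$. Then $n=\Theta(N^{1+2\delta})$, and $g=\lfloor n/s\rfloor$ satisfies $N^{2\delta}\le g\le n^\gamma$ for large $n$. The hard distribution is the even mixture of the \yes{} and \no{} metrics of Section~\ref{sec:constr}.

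\emph{The order of the stream.} First come the pairs whose distance is the same in all instances: those that involve the extra site, and those between different sites of one part. Next, for each $a<b$ in turn, come the pairs between part $a$ and part $b$. Their distances are determined by $x^{ab}$. Last come the pairs inside the $s$ sites, whose distances are determined by $(y,\pi,\omega)$.

\emph{From an algorithm to a protocol.} Take a one-pass algorithm with $S\le n^{2-\gamma}$ bits. Each player runs it on his own portion of the stream and writes the memory on the blackboard. The first player also handles the fixed pairs. The referee finishes the run and obtains $\widehat C$. The transcript has
\[
  \tbinom d2S=O\bigl(N^{(1+2\delta)(2-10\delta)}\bigr)=O(N^{2-6\delta})
\]
bits, so Lemma~\ref{lem:tv} applies for large $n$.

\emph{Estimating is impossible.} The referee knows $P$. He answers \yes{} exactly when $\widehat C\le(2-\eta)(1+3\eps)gP$. Our choice of $\eps$ gives
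\[
  (2-\eta)(1+3\eps)=2-\frac\eta4-\frac{3\eta^2}8<2(1-\eps).
\]
By Lemma~\ref{lem:gap}, the answer is correct whenever $\widehat C$ is a valid estimate and at least $\theta m/2$ groups are flagged. The second event has probability $1-o(1)$ by Lemma~\ref{lem:special}. By Lemma~\ref{lem:tv}, the answer is correct with probability at most $\frac12+\frac1{2N}$. So $\widehat C$ is valid with probability at most $\frac12+o(1)$, which is less than $2/3$ for large $n$.
\end{proof}

\section*{AI Disclosure}
This paper was written by an AI system. Its proofs have not been refereed or formally verified.

{\small
\begin{thebibliography}{MRTV26}\setlength{\itemsep}{0pt}
\bibitem[AB26]{AB26} A. Azarmehr and S. Behnezhad. Metric TSP in sublinear time: breaking two approximation. arXiv:2611.04283, 2026.
\bibitem[AKL17]{AKL17} S. Assadi, S. Khanna and Y. Li. On estimating maximum matching size in graph streams. SODA 2017.
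\bibitem[AKLY16]{AKLY16} S. Assadi, S. Khanna, Y. Li and G. Yaroslavtsev. Maximum matchings in dynamic graph streams and the simultaneous communication model. SODA 2016.
\bibitem[Ali26]{Ali26} S. Alipour. Semi-streaming estimation of the Held--Karp bound and graph-metric TSP cost. arXiv:2610.18705, 2026.
\bibitem[AMS12]{AMS12} N. Alon, A. Moitra and B. Sudakov. Nearly complete graphs decomposable into large induced matchings and their applications. STOC 2012.
\bibitem[AN21]{AN21} S. Assadi and Vishvajeet N. Graph streaming lower bounds for parameter estimation and property testing via a streaming XOR lemma. STOC 2021.
\bibitem[AN26]{AN26} S. Alipour and A. Nowzari. Sublinear-time and semi-streaming algorithms for path cover and TSP. arXiv:2610.18701, 2026.
\bibitem[BRRS24]{BRRS24} S. Behnezhad, M. Roghani, A. Rubinstein and A. Saberi. Sublinear algorithms for TSP via path covers. ICALP 2024.
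\bibitem[Chr76]{Chr76} N. Christofides. Worst-case analysis of a new heuristic for the travelling salesman problem. Technical report, Carnegie Mellon University, 1976.
\bibitem[CKK20]{CKK20} Y. Chen, S. Kannan and S. Khanna. Sublinear algorithms and lower bounds for metric TSP cost estimation. ICALP 2020.
\bibitem[CKT23a]{CKT23a} Y. Chen, S. Khanna and Z. Tan. Sublinear algorithms and lower bounds for estimating MST and TSP cost in general metrics. ICALP 2023. arXiv:2203.14798.
\bibitem[CKT23b]{CKT23b} Y. Chen, S. Khanna and Z. Tan. Query complexity of the metric Steiner tree problem. SODA 2023.
\bibitem[CT06]{CT06} T. Cover and J. Thomas. \emph{Elements of Information Theory}. Wiley, second edition, 2006.
\bibitem[GKK12]{GKK12} A. Goel, M. Kapralov and S. Khanna. On the communication and streaming complexity of maximum bipartite matching. SODA 2012.
\bibitem[KKO21]{KKO21} A. Karlin, N. Klein and S. Oveis Gharan. A (slightly) improved approximation algorithm for metric TSP. STOC 2021.
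\bibitem[KMNT20]{KMNT20} M. Kapralov, S. Mitrovi\'c, A. Norouzi-Fard and J. Tardos. Space efficient approximation to maximum matching size from uniform edge samples. SODA 2020.
\bibitem[KMW16]{KMW16} F. Kuhn, T. Moscibroda and R. Wattenhofer. Local computation: lower and upper bounds. \emph{J. ACM} 63(2), 2016.
\bibitem[Kon15]{Kon15} C. Konrad. Maximum matching in turnstile streams. ESA 2015.
\bibitem[Lov12]{Lov12} L. Lov\'asz. \emph{Large Networks and Graph Limits}. AMS, 2012.
\bibitem[LS77]{LS77} R. Lyndon and P. Schupp. \emph{Combinatorial Group Theory}. Springer, 1977.
\bibitem[MRTV26]{MRTV26} S. Mahabadi, M. Roghani, J. Tarnawski and A. Vakilian. Tight bounds for sublinear metric Steiner tree. arXiv:2611.11986, 2026.
\bibitem[MTV26]{MTV26} S. Mahabadi, J. Tarnawski and A. Vakilian. A better lower bound for sublinear metric Steiner tree. arXiv:2610.41666, 2026.
\bibitem[RS78]{RS78} I. Ruzsa and E. Szemer\'edi. Triple systems with no six points carrying three triangles. \emph{Colloq. Math. Soc. J\'anos Bolyai} 18, 1978.
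\bibitem[VY11]{VY11} E. Verbin and W. Yu. The streaming complexity of cycle counting, sorting by reversals, and other problems. SODA 2011.
\end{thebibliography}}

\appendix
\section{Sketching the size of a maximum matching}\label{sec:matching}

In the metric, ordinary sites are cheap because they are tight clusters. Here they are cheap because many instances share them, a device from~\cite{Kon15,AKLY16}.

\begin{proof}[Proof of Theorem~\ref{thm:matching}]
Put $\eps:=1/(13\alpha+1)$ and $\delta:=\gamma/10$. Let $q$ be the largest integer with $8sN^{4\delta}\le n$, so that $n=\Theta(N^{1+4\delta})$. Choose a prime $p$ with $N^{2\delta}\le p\le2N^{2\delta}$. For large $n$ we have $p>d$.

\emph{The graph.} For each $(i,j)\in\mathbb F_p^2$ draw an independent instance of (C1)--(C4), either all from the \yes{} distribution or all from the \no{} distribution. For every site $v$ create $p$ \emph{shared} vertices $(v,h)$ with $h\in\mathbb F_p$, and $p^2$ \emph{private} vertices $(v,i,j)$. Add isolated vertices to reach $n$ in total.

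Instance $(i,j)$ maps a site $v$ of part $a$ to $(v,i,j)$ if $v$ is special in that instance, and to $(v,\,i+ja)$ otherwise. It contributes the images of its edges. No edge arises twice: a private endpoint identifies the instance, and so do the two values $i+ja$ and $i+jb$ for $a\ne b$. Finally, relabel all $n$ vertices by a uniformly random permutation. There is one player for each instance and each pair $a<b$, who receives the edges of that instance between parts $a$ and $b$. The number of players is $O(N^{4\delta})\le n^\gamma$, and any further players receive no edges.

\emph{The gap.} The total number of special sites has mean $Q:=p^2d\theta m=\Omega(N^{1+3\delta})$. By Lemma~\ref{lem:special}, it lies in $[Q/2,2Q]$ with probability $1-o(1)$. Assume that it does. In the \yes{} case there is a matching of size at least $(1-\eps)Q/4$. In the \no{} case, the $sp=O(N^{1+2\delta})$ shared vertices and the covers of the copies of $\Ng$ form a vertex cover of size at most $sp+2\eps Q\le3\eps Q$. The ratio of the two bounds is $13\alpha/12>\alpha$. An $\alpha$-estimator therefore yields a test whose acceptance probabilities in the two cases differ by at least $\frac13-o(1)$.

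\emph{Switching one instance.} Suppose every message has at most $n^{2-\gamma}$ bits. Switch the $p^2$ instances from \no{} to \yes{} one at a time. We simulate a single step in the game of Section~\ref{sec:hybrid}, whose input plays the role of the switched instance.

Whichever sites are special, the labels that this instance gives to its sites form a uniformly random injection into $[n]$. The injection is thus independent of the instance, and we may draw it from the public random string. Each player of the game then knows his labeled edges and writes his message. The referee knows the special sites, so he knows which vertices have received these labels. He labels the remaining vertices at random, draws all other instances, computes their messages and runs the test. This reproduces the two distributions of the step exactly.

The transcript has $\binom d2n^{2-\gamma}=O(N^{(1+4\delta)(2-10\delta)})=O(N^{2-2\delta})$ bits. By Lemma~\ref{lem:tv}, one step changes the acceptance probability by at most $1/N$. All steps together change it by at most $p^2/N=o(1)$, a contradiction.
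\end{proof}

\end{document}
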